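\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LG}{{}^LG}
\newcommand{\LH}{{}^LH}
\newcommand{\Leta}{{}^L\eta}
\newcommand{\tJ}{\widetilde J}
\newcommand{\sT}{\mathsf T}
\newcommand{\Mant}{\mathrm{Mant}}
\newcommand{\Red}{\mathrm{Red}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}

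\title{The endoscopic averaging formula for moduli spaces of local shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an endoscopic averaging formula, including the Weil group action, for the cohomology of local shtuka spaces. It holds for every quasisplit $p$-adic group, every cocharacter and every stable virtual character of an endoscopic group, and its proof uses no Shimura varieties. This extends a formula that Bertoloni Meli obtained for unramified PEL data under global hypotheses. The parameters in our formula are those of Fargues and Scholze. We give a necessary and sufficient local condition for the formula to hold with a prescribed parameter, and verify it for all Arthur parameters of unitary and odd special orthogonal groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cohomology of a single Rapoport--Zink space is hard to describe. Shin \cite{Shin} discovered that, in the EL case, a suitable sum over the Kottwitz set is much simpler. Bertoloni Meli \cite[Theorem 1.1]{BM} found the endoscopic form of this averaging formula, which is needed when $L$-packets are not singletons. He derived it for unramified PEL data from the trace formulas for Shimura and Igusa varieties. His derivation assumes, among other things, the global multiplicity formula and the existence of enough globalizations of a local parameter. In this paper we give a local argument that applies to all groups and all cocharacters.

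Let $F/\Q_p$ be a finite extension and $G$ a quasisplit connected reductive group over $F$. Let $\mu$ be a dominant cocharacter with reflex field $E_\mu$, and put $d=\langle 2\rho_G,\mu\rangle$. For $b,b'\in B(G)$ and a representation $\rho$ of $J_b(F)$ of finite length, put
\[
\Mant_{b',b,\mu}(\rho)=(-1)^d\,[\,i_{b'}^!\,T_{r_{-\mu}}\,i_{b*}\rho\,]\otimes|\cdot|^{-d/2}
\]
in the Grothendieck group of $J_{b'}(F)\times W_{E_\mu}$. Here $T_V$ is the Hecke operator of \cite{FS} on $\Bun_G$, and $i_b$ is the inclusion of a stratum. For fixed $b'$ and $\mu$, only finitely many $b$ contribute. When $b'$ is basic, this is the cohomology of a local shtuka space for the inner form $J_{b'}$ of $G$. When $b'=1$ and $\mu$ is minuscule, it is the map $\Mant_{G,b,\mu}$ of \cite{BM}; see \cite[\S IX.3]{FS} and \cite[\S6.4]{HKW}.

Let $(H,s,\Leta)$ be a refined endoscopic datum, not necessarily elliptic. Thus $s\in Z(\widehat H)^\Gamma$ and $\Leta:\LH\to\LG$, and we also write $s$ for $\eta(s)$. A stable virtual character $\Theta$ of $H(F)$ gives a virtual representation $\Red_b\Theta$ of each $J_b(F)$, by Jacquet modules followed by endoscopic transfer. If a parameter $\varphi:W_F\to\LG$ commutes with $s$, we write
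\[
[s\mid r_{-\mu}\circ\varphi]=\sum_\tau\frac{\tr(s\mid V_\tau)}{\dim\tau}\,[\tau\otimes|\cdot|^{-d/2}],
\]
where the $V_\tau$ are the isotypic parts of $r_{-\mu}\circ\varphi|_{W_{E_\mu}}$.

There are also twisted versions $\Red_{-1/r,\beta}\Theta$ of $\Red_b\Theta$, attached to the unramified extension $F_r/F$ of degree $r$ and to Frobenius-stable classes $\beta\in B(G_{F_r})$. For $\beta=1$ one gets the twisted transfer to $G(F_r)\rtimes\sigma$ familiar from the Langlands--Kottwitz method. Let $v:W_F\to\Z$ be the degree map. The following is our main theorem.

\begin{theorem}\label{main}
Let $\Theta$ be any stable virtual character of $H(F)$.
\begin{enumerate}
\item For all $\mu$ and $b'$ we have, after forgetting the Weil group action,
\[
\sum_{b\in B(G)}\Mant_{b',b,\mu}(\Red_b\Theta)=\tr(s\mid r_{-\mu})\,\Red_{b'}\Theta .
\]
\item There are finitely many semisimple parameters $\varphi_i$ commuting with $s$, and decompositions $\Red_b\Theta=\sum_i\rho_{i,b}$ in which every constituent of $\rho_{i,b}$ has Fargues--Scholze parameter $\varphi_i$, such that for all $i$, $\mu$ and $b'$,
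\[
\sum_{b\in B(G)}\Mant_{b',b,\mu}(\rho_{i,b})=\rho_{i,b'}\boxtimes[s\mid r_{-\mu}\circ\varphi_i].
\]
\item Let $\varphi$ be a semisimple parameter commuting with $s$. The formula
\begin{equation}\label{avg}
\sum_{b\in B(G)}\Mant_{b',b,\mu}(\Red_b\Theta)=\Red_{b'}\Theta\boxtimes[s\mid r_{-\mu}\circ\varphi]
\end{equation}
holds for all $\mu$ and $b'$ if and only if the following condition holds.
\begin{itemize}
\item[(C)] For all $r\ge1$ and all $\beta$, the character $\Red_{-1/r,\beta}\Theta$ agrees on the elliptic regular set with a combination of irreducible twisted characters $\pi$ whose Fargues--Scholze parameters have the property that $\varphi_\pi(w)$ is $\widehat G$-conjugate to $s\varphi(w)$ whenever $v(w)=r$.
\end{itemize}
\end{enumerate}
\end{theorem}

We verify (C) for two families of classical groups, with no restriction on $p$ or on ramification.

\begin{theorem}\label{classical}
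Let $G$ be a quasisplit unitary group or a split odd special orthogonal group. If all constituents of $\Theta$ have semisimplified Langlands parameter $\varphi^H$, then \eqref{avg} holds with $\varphi=\Leta\circ\varphi^H$. In particular, for every Arthur parameter $\psi=\Leta\circ\psi^H$ and every $\mu$,
\[
\sum_{b\in B(G,-\mu)}\Mant_{1,b,\mu}(\Red_b S\Theta_{\psi^H})=\sum_{\pi\in\Pi_\psi}\langle\pi,ss_\psi\rangle\,\pi\boxtimes[s\mid r_{-\mu}\circ\varphi_\psi].
\]
\end{theorem}

Here $\varphi_\psi$ is the semisimple parameter attached to $\psi$. The element $s_\psi$ is trivial for tempered parameters, and its presence is forced by the case $\mu=0$.

We now compare these results with earlier work. The hypotheses of \cite{BM} were verified in \cite{BMN} for supercuspidal parameters of odd unramified unitary similitude groups. Hamann \cite{Ham} studied the formula for principal series through geometric Eisenstein series, and an appendix to that paper by Bertoloni Meli discusses the conjectural formula in general. Hansen, Kaletha and Weinstein \cite{HKW} computed the character of $\Mant$ at elliptic elements, without the Weil group action. Gulotta \cite{Gul} reached some non-elliptic elements. He identified the remaining difficulty: a sheaf on one stratum of $\Bun_G$ has unknown local terms on the deeper strata. Proposition \ref{key} determines all the local terms that we need. Fu \cite{Fu} and Hansen \cite{Han} used the formula of \cite{HKW} to prove stability results.

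Our main tool is a symmetry of the inertia stack of $\Bun_G$. A point of this stack is an isocrystal $\Phi$ with an automorphism $g$, so it carries an action of $\Z^2$. Changing the basis of $\Z^2$ turns it into an isocrystal for $F_r$ with a semilinear automorphism. We show that this turns Weil group traces on Hecke operators into excursion operators over $F_r$. The construction is modelled on Shintani descent. The resulting identity is in the spirit of the ``$S=T$'' theorem of V.~Lafforgue \cite{Laf} and of the test functions of Scholze and Shin \cite{SS}.

\section*{Outline of the paper}
Sections 2 and 3 attach to $\Theta$ a function on commuting pairs and show that it is a twisted character in every basis of $\Z^2$. The necessary comparison of transfer factors is in the appendix. Section 4 contains the geometry. In Section 5 we prove Theorem \ref{main} by crossing the walls between Weyl chambers, using a different basis for each wall. Theorem \ref{classical} is proved in Section 6.

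\subsection*{Discussion of assumptions}
Theorem \ref{main} assumes no form of the local or global Langlands correspondence. It uses \cite{FS} and the known existence of ordinary and twisted spectral transfer. The embedding $\Leta$ is part of the data; one exists whenever $G_{\mathrm{der}}$ is simply connected.

We do not prove (C) for general $G$. Twisted endoscopy predicts that the representations in (C) have parameter $w\mapsto s^{v(w)/r}\varphi(w)$. So (C) expresses the compatibility of the Fargues--Scholze correspondence with this twisted transfer, and by (3) it cannot be avoided. Theorem \ref{classical} relies on the endoscopic classification \cite{Art,Mok}, whose objects occur in its statement, and on \cite{DHKZ}.

\section{Endoscopic preparations}

We use the following notation and conventions.
\begin{itemize}
\item $\varpi$ is a uniformizer of $F$ and $\Gamma$ is its Galois group. The completed maximal unramified extension is $\breve F$, with Frobenius $\sigma$.
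\item We fix $\overline\Q_\ell\cong\C$ with $\ell\neq p$. Virtual representations have complex coefficients.
\item $A_L$ is the split center of a Levi subgroup $L$. The \emph{chamber} of a parabolic subgroup $Q=LN$ is the open cone in $X_*(A_L)_\Q$ on which the roots in $N$ are positive. We write $\delta_Q$ for the modulus character and $D_G$ for the Weyl discriminant.
\item A function on a lattice is \emph{finite} if its translates span a finite-dimensional space. A finite function on $\Z$ that vanishes for large arguments is zero.
\item For a torus, $T_\chi$ carries sheaves on the stratum $b+\chi$ to sheaves on the stratum $b$. The reciprocity map is normalized so that Fargues--Scholze parameters for tori are Langlands parameters, and $v$ is the reciprocity map followed by the valuation.
\item $\Delta$ is the corresponding Whittaker-normalized transfer factor, without the term $\Delta_{IV}$. We take it to satisfy $\Delta(\gamma_H,x\gamma x^{-1})=\Delta(\gamma_H,\gamma)\langle x^{-1}\sigma(x),s\rangle$ for stable conjugation by $x\in G(\breve F)$. The other convention amounts to inverting $s$.
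\end{itemize}

\subsection{Commuting pairs}
A \emph{pair} consists of commuting elements $\Phi\in G(\breve F)\sigma$ and $g\in G(\breve F)$. It has two commuting rational cocharacters: the Newton cocharacter $\nu_\Phi$, and the cocharacter $\nu_g$ that records the valuations of the eigenvalues of $g$.

Let $\mc X$ be the set of $G(\breve F)$-conjugacy classes of pairs with $g$ strongly regular. As $G$ is quasisplit, each class contains a pair $(\lambda\sigma,\gamma)$ with $\gamma\in G(F)$. Then $\lambda$ lies in the centralizer $T$ of $\gamma$, and only its class in $B(T)=X_*(T)_\Gamma$ matters. We use $\gamma$ as a local coordinate on $\mc X$. Define a function on $\mc X$ by
\[
c_\Theta(\lambda,\gamma)=\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\,\langle\lambda,s\rangle\,|D_H(\gamma_H)|^{1/2}\,\Theta(\gamma_H).
\]
The sum is over the stable classes $\gamma_H$ related to $\gamma$, and each of them is used to view $s$ in $\widehat T^\Gamma$. For a representation $V$ of $\widehat G$, the definition gives
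\begin{equation}\label{eigen}
\sum_{\chi\in X_*(T)}\dim V[\chi]\;c_\Theta(\lambda+\chi,\gamma)=\tr(s\mid V)\,c_\Theta(\lambda,\gamma).
\end{equation}

The lattice $X_*(A_M)^2$ acts on the pairs in a Levi subgroup $M$ by $(\Phi,g)\mapsto(x(\varpi)\Phi,\,y(\varpi)g)$.

\begin{lemma}\label{descent}
Let $P=MN$ be a parabolic subgroup. There are finitely many refined endoscopic data $e$ for $M$, whose groups $H_e$ are Levi subgroups of $H$, and normalized Jacquet modules $r_e\Theta$ on them, such that $c_\Theta$ equals
\[
c_{\Theta,P}:=\sum_e c^M_{r_e\Theta}
\]
at the pairs in $M$ for which $\nu_g$ is positive on the roots in $N$. The function $c_{\Theta,P}$ is finite under $X_*(A_M)^2$.
\end{lemma}
\begin{proof}
This is the computation of \cite[\S5.2]{BM}, expressed in terms of characters. A term $\gamma_H$ gives an embedding $A_M\subset T\to H$. Let $e$ run over the conjugacy classes of these embeddings, and let $H_e$ be the centralizer. The chamber of $P$ selects a parabolic subgroup with Levi factor $H_e$. The terms belonging to $e$ are the stable classes in $H_e$ related to $\gamma$ in $M$, and $\Delta$ restricts to the transfer factor for $M$. Now apply Casselman's character formula \cite{Cas}. The $r_e\Theta$ are stable by \cite[Lemma 3.3]{Hir}. They are finite under the center, and the factor $\Delta\cdot\langle\lambda,s\rangle$ transforms by a character.
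\end{proof}

\subsection{Change of basis}
A \emph{slope} is a rational number $t=j/r$, written in lowest terms with $r>0$. Choose integers $m,n$ with $rn-mj=1$, taking $m=0$ if $t=0$. The mutually inverse formulas
\begin{equation}\label{basis}
\Phi_t=\Phi^rg^j,\quad \delta=\Phi^mg^n,\qquad\qquad \Phi=\Phi_t^n\delta^{-j},\quad g=\Phi_t^{-m}\delta^r
\end{equation}
identify pairs with commuting elements $\Phi_t\in G(\breve F)\sigma^r$ and $\delta\in G(\breve F)\sigma^m$.

Write $\Phi_t=\beta\sigma^r$. The class of $\beta$ in $B(G_{F_r})$ is fixed by $\sigma$, and from now on $\beta$ always denotes such a class. Let $J_\beta$ and $\tJ_\beta$ be the centralizers of $\Phi_t$ in $G(\breve F)$ and in $G(\breve F)\sigma^m$. Then $\tJ_\beta$ is a twisted space under the $p$-adic reductive group $J_\beta$. For $t=0$ both are $J_b(F)$.

We may take $\beta$ to be basic in a Levi subgroup $M$ defined over $F$, with Newton cocharacter $r\nu_\Phi+j\nu_g$ in the chamber of a parabolic subgroup $P=MN$. We then say that $\beta$ has \emph{type} $P$.

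\begin{definition}
A pair, or the corresponding element $\delta\in\tJ_\beta$, is \emph{$t$-acceptable} if $\nu_g$ is positive on the roots in $N$.
\end{definition}

\begin{proposition}\label{factor}
Suppose that $\beta$ is basic. Then $H$ belongs to a twisted endoscopic datum for $\tJ_\beta$, and for some integer $k$ the function
\[
(\gamma_H,\delta)\mapsto\Delta(\gamma_H,\gamma)\,\langle\lambda,s\rangle\,\langle\kappa_H(\gamma_H),s\rangle^k
\]
is a transfer factor for this datum. Here $(\lambda,\gamma)$ is the class of the pair defined by $\delta$, and $\kappa_H$ is the Kottwitz homomorphism.
\end{proposition}

We prove this in the appendix. Note that the last factor is a character of $H(F)$.

\section{Representation theoretic preparations}

\subsection{Twisted characters}
Let $I(\tJ_\beta)$ be the space of $J_\beta$-coinvariants of the locally constant, compactly supported measures on $\tJ_\beta$. For $\phi\in I(\tJ_\beta)$ we define a measure on $\mc X$ by
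\[
O\phi=|D_G(g)|^{1/2}\,O_\delta(\phi)\,d\gamma .
\]
The orbital integral is formed with the same Haar measure $d\gamma$ on the centralizer $T(F)$, so $O\phi$ involves no choices. A \emph{virtual character} of $\tJ_\beta$ is a finite linear combination of twisted characters of irreducible representations of $J_\beta$. We use the following standard results; see \cite{Clo,Kaz,KR,HL}.

\begin{fact}\label{harmonic}
\begin{enumerate}
\item Virtual characters are locally integrable functions.
\item An element of $I(\tJ_\beta)$ is zero if its regular orbital integrals vanish, or if all virtual characters vanish on it.
\item Let $\widetilde L$ be a maximal proper Levi subspace of $\tJ_\beta$. On the elliptic regular set of $\widetilde L$, the normalized character of a properly induced representation agrees with a normalized virtual character of $\widetilde L$.
\end{enumerate}
\end{fact}

Call $\phi$ \emph{cuspidal} if its non-elliptic regular orbital integrals vanish. By (2), applied to Levi subspaces, this is equivalent to the vanishing of all properly induced characters on $\phi$. In particular, the Bernstein center preserves cuspidality.

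\begin{lemma}\label{detect}
Let $\rho$ be a virtual representation of $J_b(F)$. Suppose that its character vanishes at every $0$-acceptable strongly regular $g$ that is elliptic in the centralizer of $\nu_g$. Then $\rho=0$.
\end{lemma}
\begin{proof}
By Casselman's formula and finiteness under the center, every Jacquet module of $\rho$, including $\rho$ itself, has character zero on the elliptic set.

For each Levi subgroup $L$, choose a complement $R_L$ to the properly induced virtual representations that is stable under the normalizer of $L$. Restriction to the elliptic set is injective on $R_L$ by \cite{Kaz}. Write $\rho=\sum_L\mathrm{Ind}(\rho_L)$, where $L$ runs over conjugacy classes and $\rho_L\in R_L$ is invariant under the normalizer. Suppose that $L$ is maximal with $\rho_L\ne0$. By the geometric lemma, the Jacquet module of $\rho$ at $L$ is a positive multiple of $\rho_L$ on the elliptic set. This is a contradiction.
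\end{proof}

\subsection{The maps $\Red$}
Let $\beta$ have type $P=MN$. The \emph{parameter} $\varphi_\pi:W_{F_r}\to\LG$ of an irreducible representation $\pi$ of $J_\beta$ is the Fargues--Scholze parameter of $\pi\otimes\delta_P^{1/2}$, composed with ${}^LM\to\LG$. This is the normalization used in Theorem \ref{main}.

\begin{proposition}\label{red}
For each $t$ and $\beta$ there is a unique virtual character $\Red_{t,\beta}\Theta$ of $\tJ_\beta$ such that
\begin{equation}\label{reddef}
(\Red_{t,\beta}\Theta)(\phi)=\int_{\mc X}c_\Theta\,O\phi
\end{equation}
for all $\phi$ with $t$-acceptable support. For fixed $t$, only finitely many parameters occur in these virtual characters. If $\beta$ is basic, $\Theta$ is tempered, and $s$ and $\Leta$ are bounded, then $\Red_{t,\beta}\Theta$ is tempered.
\end{proposition}
\begin{proof}
The endoscopic transfer of a stable virtual character is a virtual character, and it is tempered under the stated conditions. This is \cite{Art96} in the ordinary case and \cite[Ch.~XI]{MW} in the twisted case. For basic $\beta$, existence therefore follows from Proposition \ref{factor} and the Weyl integration formula. For $\beta$ of type $P$, Lemma \ref{descent} shows that we can take
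\begin{equation}\label{redlevi}
\Red_{t,\beta}\Theta=\delta_P(g)^{-1/2}\sum_e\Red^M_{t,\beta}(r_e\Theta).
\end{equation}
Uniqueness follows from finiteness under $A_M$.

Up to translation by $X_*(A_M)$ there are finitely many $\beta$ of type $P$. Such a translation does not change $\tJ_\beta$, and $c_{\Theta,P}$ is finite. So only finitely many parameters occur.
\end{proof}

For $t=0$, formula \eqref{redlevi} is the definition of $\Red_b\Theta$ in \cite[\S5.3]{BM}, where $P$ is called $P(\nu_b)^{op}$.

\section{Cohomology of the inertia stack}

\subsection{Traces}
Fix a slope $t$. Let $\mc B$ be the stack of $G$-bundles on the Fargues--Fontaine curve $Y/\Fr^r$ of $F_r$, and let $\theta$ be its automorphism induced by $\Fr^m$. A fixed point of $\theta$ is a $G$-bundle on $Y$ with commuting automorphisms $\Phi_t$ and $\delta$ lying over $\Fr^r$ and $\Fr^m$. By \eqref{basis}, the fixed point stack is the inertia stack $\mc I$ of $\Bun_G$, whatever the value of $t$.

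Let $\mc O=\Z_\ell[\sqrt p]$ and $\Lambda=\mc O/\ell^k$. We use the six operations of \cite{GHW}. By the K\"unneth formula \cite[\S V.7]{FS}, the category $D(\mc B,\Lambda)$ is self-dual, with unit $\Delta_!\Lambda$ and counit $R\Gamma_c\circ\Delta^*$. Hence continuous functors are given by kernels, and the categorical trace of $\theta$ is $R\Gamma_c(\mc I,\Lambda)$.

On the other hand, the Harder--Narasimhan stratification gives a semiorthogonal decomposition of the compact objects, with coefficients in $\Lambda$, $\mc O$ or $\C$ \cite[\S\S V.4, VII.7]{FS}. Traces are additive, so $H^0$ of the trace is the direct sum of the twisted cocenters of the $J_\beta$. We obtain maps
\[
\mc H_t:=\bigoplus_\beta I(\tJ_\beta)\longrightarrow\widehat{\mc H}:=\Big(\varprojlim_k H^0_c(\mc I,\mc O/\ell^k)\Big)\otimes_{\mc O}\C .
\]
They are injective by Fact \ref{harmonic}(2), since suitably normalized regular orbital integrals of $\mc O$-valued measures lie in $\mc O$. We write $\mc H=\mc H_0$, and we write $i_\beta(\phi)$ for the image of $\phi\in I(\tJ_\beta)$. If $\phi$ is bi-invariant under an open pro-$p$ subgroup $K$, then $i_\beta(\phi)$ is the class of the compact object $i_{\beta!}\,\text{c-Ind}_K\mb 1$ with the twisted endomorphism $\phi$. We orient the identification of the trace with $R\Gamma_c(\mc I,\Lambda)$ so that, for basic $\beta$, this is $\phi$ extended by zero from $[\tJ_\beta/J_\beta]$.

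Two kinds of operators act on $\widehat{\mc H}$. Let $V$ be a representation of $\widehat G\rtimes W_E$ over $\mc O$, for some finite extension $E/F$, and let $w\in W_E$.

First, if $w\in W_{F_r}$, we have the excursion operator $S^t_{V,w}$ of $\mc B$ attached to the function $\varphi\mapsto\tr(\varphi(w)\mid V)$. It preserves each summand of $\mc H_t$. It acts there through the element of the Bernstein center whose value at $\pi$ is $\tr(\varphi_\pi(w)\mid V)$; see \cite[Theorem IX.7.2]{FS}, and \cite{HI} for the modulus character.

Second, the left adjoint $T_{V^\vee}$ of $T_V$, with the automorphism given by $w$, acts on the trace of the identity of $D(\Bun_G)$. We multiply this operator by $(-1)^d$, where $d$ is the parity of $V$, and call it $\sT_{V,w}$. We put $\sT_V=\sT_{V,1}$. These operators preserve $\mc H$, because Hecke functors preserve compact objects.

A \emph{family} $\rho=(\rho_b)_{b\in B(G)}$ of virtual representations defines a functional on $\mc H$. It is induced by $R\mathrm{Hom}(-,\bigoplus_b i_{b*}\rho_b)$. By adjunction, $\sT_{V,w}\rho$ is again a family, and
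\begin{equation}\label{heckemant}
(\sT_{r_{-\mu},w}\,\rho)_{b'}=|w|^{d/2}\sum_b\tr\big(w\mid\Mant_{b',b,\mu}(\rho_b)\big).
\end{equation}

\subsection{Acceptable elements}
The next result is a version of the principle of Fujiwara and Varshavsky \cite{Var} that contracting fixed points have naive local terms. Compare \cite{Gul}.

\begin{proposition}\label{local}
Let $\tJ_\beta^+\subset\tJ_\beta$ be the $t$-acceptable set. Then $\mc U=[\tJ^+_\beta/J_\beta]$ is an open substack of $\mc I$. If $\phi$ is supported in $\tJ_\beta^+$, then $i_\beta(\phi)$ is the extension by zero of $\phi\in H^0_c(\mc U)$.
\end{proposition}
\begin{proof}
\emph{Openness.} In a family, the characteristic polynomial of $g$ in any representation is a continuous function with values in $F[X]$. Its factorization by slopes gives, locally on the base, a reduction of the bundle to the centralizer of $\nu_g$. At an acceptable point this reduction is semistable. Semistability is an open condition and the Kottwitz invariant is locally constant, so $\beta$ is constant nearby.

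The automorphism group of the bundle $\beta$ is $J_\beta\ltimes\mc V$, where $\mc V$ is an iterated extension of positive Banach--Colmez spaces \cite[Proposition III.5.1]{FS}. For acceptable $\delta$, the operator $\mathrm{Ad}(\delta^{-1})$ is topologically nilpotent on the graded pieces of $\mc V$. So $u\mapsto u\delta u^{-1}$ is an isomorphism $\mc V\to\mc V\delta$. This identifies the acceptable locus over the stratum with $\mc U$.

For the second assertion we may replace $\mc B$ by the open substack of generizations of $\beta$, in which the stratum is closed. We may extend scalars to $C=\C_p^\flat$ \cite[Corollary V.2.3]{FS}. We may also take $\phi$ to be the characteristic measure of $\Omega=K\delta K$ with $K$ small.

\emph{A contracted ball.} Let $\mc M$ be the framed chart $\widetilde{\mc M}_\beta$ of \cite[\S V.3]{FS}, with origin $0$. It classifies torsors under the unipotent group on the curve attached to the isocrystal $\mathrm{Lie}\,N$. The punctured chart $\mc M^\circ$ is a spatial diamond. Its rank one points, together with a choice of real absolute value, form an $\mathbb R_{>0}$-torsor over a compact Hausdorff space. Trivializing this torsor gives a continuous radius $\varrho:|\mc M_C|\to[0,\infty)$. Over a chart of $\mc M^\circ$ with pseudouniformizer $u$, it equals $\log|p^\flat|/\log|u|$ times a positive continuous function on the chart. Its sublevel sets are quasicompact and form a basis of neighborhoods of $0$; see \cite[Proposition V.3.6 and proof of Proposition V.4.2]{FS}.

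The locally profinite monoid of Lie algebra endomorphisms of the isocrystal acts on $\mc M$. Its zero element maps $\mc M$ to $0$, and the powers of $\mathrm{Ad}(g)$ tend to zero. Since $\delta^r$ acts as $g$, there is an $h$ such that, for small $K$, every element of $\Omega^h$ at least halves $\varrho$. Replace $\varrho(x)$ by
\[
\max_{0\le i<h}\ \sup_{\delta'\in\Omega^i}2^{i/h}\varrho(\delta'x),\qquad\Omega^0:=K .
\]
Then $D=\{\varrho\le1\}$ is proper and $K$-stable, and $\Omega D\subset D'=\{\varrho<1\}$.

The geometric fibers of $D\setminus0\to\mc M^\circ$ are inverse limits of half-open annuli, so they have no compactly supported cohomology. Hence
\begin{equation}\label{ball}
R\Gamma(D,A)=A_0\qquad\text{for all }A\in D(\mc B,\Lambda).
\end{equation}

\emph{Support of the class.} The map $f:[\mc M/K]\to\mc B$ is separated and cohomologically smooth. Put $\mc Q=f_!\omega_f$, and let $\mc P$ be the $!$-pushforward of $\Lambda$ from $[0/K]$. Then $R\mathrm{Hom}(\mc Q,A)=A_0^K=R\Gamma_c(\mc P\otimes A)$, so $\mc P$ and $\mc Q$ are dual. A twisted endomorphism of $\mc P$ is thus an element of $H^0_c(\mc Q\otimes\theta\mc P)$, and its class in the trace is its image under the evaluation map $\mc Q\boxtimes\mc P\to\Delta_!\Lambda$.

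By \eqref{ball}, $\mc P$ is also the $!$-pushforward of $\Lambda$ from $[D/K]$. The graph of $\Omega$ is closed in $[D'/K]\times_{\mc B,\theta}[D/K]$ and finite \'etale over $[D/K]$. It therefore has a compactly supported cycle class with coefficients in $\omega_f$. Restriction to $0$ shows that this class represents the endomorphism $\phi$ of $\mc P$. The evaluation map restricts it to $[D'/K]\times_{\mc B}\mc I$ and then integrates along $f$. An element of $\Omega$ has no fixed point in $D$ other than $0$. So the class of $(\mc P,\phi)$ comes from $H^0_c(\mc U)$.

\emph{Value of the class.} The substack $\mc U$ is open and closed in the part of $\mc I$ lying over the closed stratum. So we may compute after restricting to that stratum. Let $\chi(\delta)$ be the scalar by which conjugation by $\delta$ acts on the line $R\Gamma_c(\mc V,\Lambda)$.

We have $\mc P=i_{\beta!}\,\text{c-Ind}_K\mb1\otimes R\Gamma_c(\mc V,\Lambda)$, and right translation by $\delta$ acts on the second factor by $\chi(\delta)^{-1}$. So the class of $(\mc P,\phi)$ is $\chi(\delta)^{-1}i_\beta(\phi)$.

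In the geometric description, the cycle class of the point $\delta\in\mc V\delta$ is pulled back along $u\mapsto u\delta u^{-1}$ and integrated over $\mc V$. On graded pieces this map is $-\mathrm{Ad}(\delta)(1-\mathrm{Ad}(\delta^{-1}))$. Automorphisms of a positive Banach--Colmez space act on its compactly supported cohomology through an unramified character \cite{HI}, and $-(1-\mathrm{Ad}(\delta^{-1}))$ is a compact element. The result is therefore $\chi(\delta)^{-1}\phi$, which proves the proposition.
\end{proof}

\begin{corollary}\label{transport}
Let $\phi\in\mc H_t$ be supported on elements that are both $t$-acceptable and $t'$-acceptable. There is $\phi'\in\mc H_{t'}$, with $t'$-acceptable support and $O\phi'=O\phi$, which has the same image as $\phi$ in $\widehat{\mc H}$.
\end{corollary}
\begin{proof}
The intersection of the two open substacks has two presentations as a locally profinite groupoid. The bitorsor between them identifies the two spaces of coinvariants, over any $\mc O$-algebra. It preserves orbital integrals, since these are the restrictions to the closed substacks $[*/T(F)]$.
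\end{proof}

Let $Q$ be a parabolic subgroup with Levi factor $L$. Let $\mc C_L$ be the space of locally constant, compactly supported measures on the classes of pairs in $L$ with $g$ elliptic and strongly regular in $L$. At such pairs $\nu_\Phi$ and $\nu_g$ lie in $X_*(A_L)_\Q$.

We call $f\in\mc C_L$ \emph{$Q$-positive} if $\nu_g$ lies in the chamber of $Q$ on its support. We may then view $f$ as a measure on $\mc X$, and its support is $t$-acceptable for all large $t$. Choose any $t$ for which it is acceptable, write $f=O\phi$ with $\phi$ of acceptable support, and let $\epsilon(f)\in\widehat{\mc H}$ be the image of $\phi$. By Corollary \ref{transport}, this does not depend on the choices.

\begin{proposition}\label{lefschetz}
For $Q$-positive $f$ we have $\sT_V\,\epsilon(f)=\epsilon(f^V)$, where $f\mapsto f^V$ is the transpose of the operator on the left side of \eqref{eigen}.
\end{proposition}
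\begin{proof}
Write the Hecke functor as $h_{2!}(h_1^*(-)\otimes\mc S)$. Here $h_1$ and $h_2$ are proper, and the Satake sheaf $\mc S$ is universally locally acyclic for $h_2$. On traces, $h_1^*$ induces pullback to the inertia stack of the Hecke stack. The functor $h_{2!}(-\otimes\mc S)$ induces integration against the relative characteristic class of $\mc S$, whose formation commutes with base change \cite[\S4]{HKW}.

Both projections preserve the stable class of $g$. Over a pair $(\lambda,\gamma)$, the modifications fixed by $\gamma$ are those of the underlying $T$-bundle. They are isolated, they are indexed by $\chi\in X_*(T)$, and they replace $\lambda$ by $\lambda+\chi$. The local term at $\chi$ is $(-1)^d\dim V[\chi]$ by \cite[\S5.1]{HKW}.
\end{proof}

\subsection{Change of basis with legs}

\begin{proposition}\label{reglue}
\begin{enumerate}
\item Every $S^t_{V,w}$ commutes with all $S^0_{V',w'}$ and all $\sT_{V'}$.
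\item If $v(w)=r>0$, then $S^{-1/r}_{V,w}=\sT_{V,w}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We work with coefficients in $\Lambda$. Put $W=V\boxtimes V^\vee$ and $M_t=H^0\Tr(T_W\theta)$. The trace is the compactly supported cohomology of the Satake sheaf on the stack of bundles $\mc E$ with a modification $\delta:\theta\mc E\dashrightarrow\mc E$ at two legs.

The kernel of $T_W$ is obtained by applying a Hecke functor for $G\times G$ to $\Delta_!\Lambda$. So by \cite[Corollary IX.2.3]{FS}, this cohomology is a constant sheaf as the legs vary in $(\Spd\C_p)^2$, and the descent datum gives the Weil group actions on $M_t$. By definition,
\[
S^t_{V,w}=\mathrm{ann}\circ(w,1)\circ\mathrm{cr}.
\]
The creation and annihilation maps are induced over the diagonal by $\mb1\to V\otimes V^\vee\to\mb1$.

The legs define divisors $\xi_1,\xi_2$ on $Y$. Let $U\subset(\Spd\C_p)^2$ be the open locus where $\xi_1\neq\Fr^i\xi_2$ for all $i\ne0$. It contains the diagonal. It is connected: via the second projection, it is a profinite \'etale tower of connected curves $Y$, formed over finite extensions of $F$, each with a discrete set of classical points removed.

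Over $U$, the translates of $\xi=\xi_1+\xi_2$ are disjoint. Let $\mc N\to U$ classify the following data:
\begin{itemize}
\item a $G$-bundle on $Y\setminus\Fr^\Z\xi$ with commuting automorphisms $\Phi$ and $g$, lying over $\Fr$ and the identity;
\item an extension $\mc L$ of this bundle across $\xi$, for which $g$ is meromorphic.
\end{itemize}
Define $\Phi_t$ and $\delta$ by \eqref{basis}. Extend the bundle over all of $Y$ by means of the extensions $\Phi_t^{\,i'}\delta^i\mc L$, for $i'\in\Z$ and $0\le i<r$. Each translate of $\xi$ is used exactly once, because $m$ is prime to $r$. The resulting bundle is $\Phi_t$-equivariant. The map $\delta$ is an isomorphism except along $\Fr^{r\Z}\xi$. At $\xi$ it is the modification between $\mc L$ and $\Phi_t^{-m}\delta^r\mc L=g\mc L$.

Restriction gives an inverse to this construction. So for every $t$, the stack of modifications over $U$ is $\mc N$, and its map to the local Hecke stack is $(\mc L,g\mc L)$. We obtain an isomorphism of constant sheaves on the connected space $U$, hence an isomorphism $M_t\cong M_0$. It commutes with creation and annihilation, since these come from maps of sheaves on the local Hecke stack.

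Now restrict to the locus where $\xi_1\notin\Fr^\Z\xi_2$. There $\mc L=(\mc L_1,\mc L_2)$, and the group generated by $\Phi$ and $g$ acts on $\mc N$ and its Satake sheaf by moving $(\xi_1,\mc L_1)$ alone. The partial Frobenius for the slope $t$ is the action of $\Phi_t=\Phi^rg^j$, and for the slope $0$ it is the action of $\Phi$. The element $g$ acts by the rotation
\[
(\mc E_0\dashrightarrow\mc E_1\dashrightarrow\mc E_0)\longmapsto(\mc E_1\dashrightarrow\mc E_0\dashrightarrow\mc E_1).
\]
Let $R$ be the automorphism of $M_0$ given by the cyclicity $\Tr(T_VT_{V^\vee})\cong\Tr(T_{V^\vee}T_V)$, followed by the geometric commutativity constraint. The rotation induces $R^{\pm1}$. Therefore, with all maps on the right taken for the slope $0$,
\begin{equation}\label{rotation}
S^t_{V,w}=\mathrm{ann}\circ R^{\,\varepsilon jv(w)/r}\circ(w,1)\circ\mathrm{cr},
\end{equation}
where $\varepsilon$ is a sign that depends only on conventions.

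The functors $T_{V'}$ and the excursion operators of $\Bun_G$ commute with the Hecke action, compatibly with its monoidal and Weil-equivariant structures. So they act on $M_0$ and commute with each of the four maps in \eqref{rotation}. This proves (1).

The map on traces induced by a left adjoint functor is the composite of the unit, cyclicity and the counit. The geometric commutativity constraint is $(-1)^d$ times that of $\mathrm{Rep}\,\widehat G$ \cite[\S VI.9]{FS}. Hence $\mathrm{ann}\circ R\circ(w,1)\circ\mathrm{cr}=\sT_{V,w}$.

It remains to show that $\varepsilon=-1$. Take $G=\Gm$, the tautological $V$, and the functional given by $(\lambda,\gamma)\mapsto x^\lambda$ with $x\in\C^\times$. Then $R$ acts as $\sT_V$, that is, by $x$. By \eqref{basis}, multiplying $\delta$ by $\varpi$ changes $\lambda$ by $-j$. So $S^t_{V,w}$ acts by $x^{-j}$ when $v(w)=r$, as required.
\end{proof}

\section{Cohomology of local shtuka spaces}

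\subsection{Recursions}
Fix a parabolic subgroup $Q$ with Levi factor $L$. For $f\in\mc C_L$ and $x,y\in X_*(A_L)$, let $f[x,y]$ be the translate of $f$.

Let $a\in X_*(A_L)$ lie in the closure of the chamber of $Q$. Let $V_a$ be the representation of $\LG$ with extreme weight $a$, normalized so that ${}^LL$ acts on the line of weight $a$ through the character $a$. Choose $w\in W_{F_r}$ with image $\varpi$ under the reciprocity map of $F_r$, and put
\[
h_a=\sum_i(-1)^i\,\sT_{\wedge^iV_a}X^{\dim V_a-i},\qquad p_{t,a}=\sum_i(-1)^i\,S^t_{\wedge^iV_a,w}X^{\dim V_a-i}.
\]
A sequence $(u_N)$ in $\widehat{\mc H}$ \emph{satisfies} $\sum_i z_iX^i$ if $\sum_i z_iu_{N+i}=0$ for all $N$. Both polynomials are monic with invertible constant term. So a sequence that satisfies one of them for large $N$ extends uniquely to all $N\in\Z$.

\begin{lemma}\label{iota}
There is a linear map $\iota_Q:\mc C_L\to\mc H$, equal to $\epsilon$ on $Q$-positive measures, such that for all $f$, $t$ and $a$ as above:
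\begin{enumerate}
\item the sequence $\iota_Q(f[Na,0])$ satisfies $h_a$;
\item the sequence $\iota_Q(f[-jNa,rNa])$ satisfies $p_{t,a}$;
\item for every family $\rho$, the function $y\mapsto\rho(\iota_Q(f[0,y]))$ is finite.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a lattice point $a_0$ in the chamber of $Q$. We first prove (1) and (2) for $\epsilon$, for $Q$-positive $f$ and $N\ge0$.

By Proposition \ref{lefschetz}, $h_a$ acts on measures as $\prod_\chi(X-\chi)$, where $\chi$ runs over the weights of $V_a$ and acts by translation. As $a$ is one of these weights, (1) follows.

For (2), suppose first that $r\nu_\Phi+j\nu_g$ lies in the chamber on the support of $f$. Then $\epsilon(f)$ is a sum of classes $i_\beta(\phi)$ with $\beta$ of type $Q$. Translation by $(-ja,ra)$ fixes $\Phi_t$ and multiplies $\delta$ by the central element $a(\varpi)$. Taking the factor $|D_G|^{1/2}$ into account, it acts on $\phi$ by the element of the Bernstein center whose value at $\pi$ is the central character of $\pi\otimes\delta_Q^{1/2}$ at $a(\varpi)$. By compatibility with central characters \cite[Theorem IX.0.5]{FS}, this value is an eigenvalue of $\varphi_\pi(w)$ on $V_a$. So (2) holds.

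For any $Q$-positive $f$, this argument applies to $f[N'a_0,0]$ with $N'$ large. The expression that (2) requires to vanish satisfies $h_{a_0}$ as a sequence in $N'$, by (1) and Proposition \ref{reglue}(1). So it vanishes for $N'=0$ as well.

For arbitrary $f$, extend the sequence $\epsilon(f[0,N'a_0])$ backwards by means of $p_{0,a_0}$, and let $\iota_Q(f)$ be its term at $N'=0$. The expressions in (1) and (2), formed for $f[0,N'a_0]$, satisfy $p_{0,a_0}$ in $N'$ and vanish for large $N'$. So (1) and (2) hold in general.

We have $\iota_Q(f)\in\mc H$ when $\nu_\Phi$ and $\nu_g$ both lie in the chamber. The coefficients of $h_{a_0}$ and $p_{0,a_0}$ preserve $\mc H$, so this holds for all $f$.

Finally, by (2) with $t=0$, the elements $\iota_Q(f[0,y])$ lie in a finitely generated module over the excursion operators of $\Bun_G$. Such a module involves finitely many $b$, and on these $\rho$ is a finite sum of eigenfunctionals. This gives (3).
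\end{proof}

\subsection{Wall crossing}
For a family $\rho$ and a stable virtual character $\Theta$, define a functional on $\mc C_L$ by
\[
E_Q(f)=\rho(\iota_Q(f))-\int c_{\Theta,Q}\,f .
\]
The function $y\mapsto E_Q(f[0,y])$ is finite, by Lemmas \ref{descent} and \ref{iota}.

\begin{lemma}\label{cusp}
Let $\beta$ have type $P=MN$, and suppose that $E_P=0$. Let $\psi\in I(\tJ_\beta)$ be cuspidal, with $\nu_\Phi$ and $\nu_g$ in the chamber of $P$ on the support of $O\psi$. Then $i_\beta(\psi)\in\mc H$ and $\rho(i_\beta(\psi))=(\Red_{t,\beta}\Theta)(\psi)$.
\end{lemma}
\begin{proof}
The conjugacy class of $\nu_g$ is locally constant on $\tJ_\beta$. By Fact \ref{harmonic}(2), we may therefore truncate $\psi$ to the set where $\nu_\Phi$ and $\nu_g$ are central in $M$ and lie in the chamber. This set is both $t$-acceptable and $0$-acceptable. Corollary \ref{transport} gives $i_\beta(\psi)=\sum_b i_b(\psi_b)$, where each $b$ has type $P$ and $\sum_b O\psi_b=O\psi$.

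Since $E_P=0$, the characters of $\rho_b$ and $\Red_b\Theta$ agree at acceptable elliptic regular elements. The $\psi_b$ are cuspidal, so local integrability gives $\rho(i_\beta(\psi))=\int c_\Theta\,O\psi$. Now apply \eqref{reddef}.
\end{proof}

\begin{proposition}\label{key}
If $\rho$ is the family $\Red\,\Theta=(\Red_b\Theta)_b$, then $E_Q=0$ for all $Q$.
\end{proposition}
\begin{proof}
We may assume that $\nu_\Phi=\nu$ and $\nu_g=\nu'$ are constant on the support of $f$. Suppose that $\nu$ lies in the closed chamber of $Q$. If $f$ is $Q$-positive, its support is $0$-acceptable, so $E_Q(f)=0$ by \eqref{reddef}. By finiteness, the same holds without positivity.

Every $\nu$ lies in some closed chamber. So it suffices to prove that $E_Q=E_{Q'}$ for adjacent parabolic subgroups $Q,Q'$ with Levi factor $L$. They generate a parabolic subgroup $P=MN$, and $L$ is a maximal proper Levi subgroup of $M$. By induction on $\dim A_L$ we have $E_P=0$. By finiteness, we may assume that $f$ is $Q$-positive.

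\emph{Step 1: choice of the slope.} Let $\alpha$ be a root of $A_L$ in $M$. Since $\langle\alpha,\nu'\rangle\ne0$, there is a slope $t=j/r$ with $\langle\alpha,r\nu+j\nu'\rangle=0$. Let $\nu_M$ and $\nu'_M$ be the projections to $X_*(A_M)_\Q$. Then $\nu'_M$ lies in the chamber of $P$. In Steps 2 and 3 we assume that
\begin{equation}\label{deep}
\nu_M\text{ and }r\nu+j\nu'\text{ also lie in the chamber of }P.
\end{equation}
After decomposing $f$, its support then corresponds to a single $\beta$, which has type $P$.

\emph{Step 2: the difference is cuspidal.} Let $a$ be a lattice point in the chamber of $Q'$, and put $f_N=f[-jNa,rNa]$. For large $N$, the measure $f_N$ is $Q'$-positive, so $\iota_{Q'}(f_N)=i_\beta(\phi_N)$ with $O\phi_N=f_N$. By Lemma \ref{iota}(2), we have $\iota_{Q'}(f_N)=i_\beta(\phi_N)$ for all $N$, with suitable $\phi_N\in I(\tJ_\beta)$. Moreover $\Pi(\phi_N)$ is a finite function of $N$ for every virtual character $\Pi$. Put $\phi_{Q'}=\phi_0$. Each of the following three identities is obtained by evaluating at $N=0$ an identity of finite functions that holds for large $N$.
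\begin{itemize}
\item We have $(\Red_{t,\beta}\Theta)(\phi_{Q'})=\int c_{\Theta,Q'}f$.
\item If $\Pi$ is properly induced, then $\Pi(\phi_{Q'})=\int u_\Pi f$. Here $u_\Pi$ is $\delta_P(g)^{1/2}$ times the normalized virtual character of $\widetilde L$ given by Fact \ref{harmonic}(3). It is finite under $A_L$ and does not depend on $Q'$.
\item If $\chi$ is a complex character of $X_*(A_M)_\Q$, viewed as a function on $\tJ_\beta$ through the projection of $\nu_g$, then $\Pi(\chi\phi_{Q'})=\chi(\nu'_M)\,\Pi(\phi_{Q'})$ for all $\Pi$.
\end{itemize}
The same construction for $Q$ gives an element $\phi_Q$. By the second identity, $\psi=\phi_Q-\phi_{Q'}$ is cuspidal. By the third, $O\psi$ is supported where $\nu_g=\nu'_M$, and there $\nu_\Phi=\nu_M$.

\emph{Step 3: comparison.} Lemma \ref{cusp} applies to $\psi$. Together with the first identity it gives
\[
\rho\big(\iota_Q(f)-\iota_{Q'}(f)\big)=(\Red_{t,\beta}\Theta)(\psi)=\int(c_{\Theta,Q}-c_{\Theta,Q'})\,f .
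\]
So $E_Q(f)=E_{Q'}(f)$.

\emph{Step 4: removal of \eqref{deep}.} The only property of $(\rho,\Theta)$ used in Steps 2 and 3 is $E_P=0$. By Proposition \ref{lefschetz} and \eqref{eigen}, this property also holds for $(\sT_V\rho,\tr(s\mid V)\Theta)$, for every virtual representation $V$ of $\widehat G$.

Let $a$ be a lattice point in the chamber of $P$. Replacing $f$ by $f[Na,0]$ does not change $t$, and it achieves \eqref{deep} for all $N\ge N_0$. So $E_Q-E_{Q'}$ vanishes on $f[Na,0]$ for $N\ge N_0$, simultaneously for all the pairs $(\sT_V\rho,\tr(s\mid V)\Theta)$. The recursion $h_a$ is the same for $Q$ and $Q'$. It expresses the value at $N$ through values at larger $N$ for other pairs of this form. Descending induction gives the vanishing at $N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\rho=\Red\,\Theta$. For every $Q$ and every $Q$-positive $f$, Propositions \ref{lefschetz} and \ref{key} and formula \eqref{eigen} give
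\[
(\sT_V\rho)(\epsilon(f))=\int c_\Theta\,f^V=\tr(s\mid V)\,\rho(\epsilon(f)).
\]
By Lemma \ref{detect}, a family that vanishes on all these $\epsilon(f)$ is zero. So $\sT_V\rho=\tr(s\mid V)\rho$, and we conclude by \eqref{heckemant}.
\end{proof}

\subsection{The Weil group action}

\begin{proposition}\label{weil}
Let $t=-1/r$, and let $z$ be a polynomial in the operators $\sT_{V,w}=S^t_{V,w}$ with $v(w)=r$. Then $z\,\Red\,\Theta=0$ if and only if $z\,\Red_{t,\beta}\Theta$ vanishes on the elliptic regular set for every $\beta$.
\end{proposition}
\begin{proof}
Let $\rho=\Red\,\Theta$. Take a $Q$-positive $f$ on whose support the class of $\Phi_t$ in $L$ is constant, and a lattice point $a$ in the chamber of $Q$. For $N'\ge0$ put
\[
A(N,N')=(z\rho)\big(\epsilon(f[Na,N'a])\big).
\]
This is finite in $N'$ by Lemma \ref{iota}(3). It is finite in $N$ by Lemma \ref{iota}(1), because $z\rho$ is an eigenvector of all $\sT_V$.

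Whenever the class $\beta$ belonging to $f[Na,N'a]$ has type $Q$, write $f[Na,N'a]=O\phi$ and put $B(N,N')=(\Red_{t,\beta}\Theta)(z\phi)$. As $(N,N')$ varies, neither $\tJ_\beta$ nor the action of $z$ changes, and $\phi$ changes by a central translation and a scalar. Since $c_{\Theta,Q}$ is finite, $B$ is the restriction of a finite function on $\Z^2$.

For the same reason, the cuspidal element $z\phi$ satisfies the hypotheses of Lemma \ref{cusp} when $N'$ is large and $N$ is large compared with $N'$. In that range $A=B$. By finiteness, $A$ vanishes identically if and only if $B$ does.

The vanishing of all $A$ means that $z\rho=0$, by Lemma \ref{detect}. The vanishing of all $B$ means that each $z\,\Red_{t,\beta}\Theta$ vanishes at acceptable elliptic regular elements. By finiteness under the center, it then vanishes at all elliptic regular elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
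A linear combination of characters of finite-dimensional representations of $W_{E_\mu}$ is determined by its values at elements of positive degree. So by \eqref{heckemant}, formula \eqref{avg} for all $\mu$ and $b'$ says that $\Red\,\Theta$ is killed by the operators
\[
\sT_{V,w}-\tr(s\varphi(w)\mid V),\qquad V=r_{-\mu},\quad w\in W_{E_\mu},\quad v(w)>0 .
\]
By Proposition \ref{weil}, this holds if and only if those with $v(w)=r$ kill each $\Red_{-1/r,\beta}\Theta$ on the elliptic set.

Decompose $\Red_{-1/r,\beta}\Theta$ into simultaneous eigenvectors for these operators. They preserve cuspidal functions, so the condition says that every component with a nonzero system of eigenvalues vanishes on the elliptic set. The traces of the $r_{-\mu}$ with $w\in W_{E_\mu}$ separate the semisimple $\widehat G$-conjugacy classes in $\widehat Gw$. So the condition is (C), which proves (3).

For (2), we pass to traces in the spectral action \cite[Corollary X.1.3]{FS}. This gives an action on $\mc H$ of the ring $\mc R$ of invariant functions of $(\varphi,x)$, where $\varphi$ is a parameter and $x\in\widehat G$ centralizes it. The excursion operators act as usual. After normalizing the coordinate $x$, the operator $\sT_{V,w}$ is the Chern character $\tr(x\varphi(w)\mid V)$; see \cite{BN,GKRV}.

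By Proposition \ref{red}, the family $\rho=\Red\,\Theta$ involves finitely many semisimple parameters. By (1), it is killed by all $\tr(x\mid V)-\tr(s\mid V)$. A semisimple conjugacy class of $\widehat G$ meets a reductive subgroup in finitely many classes, so these conditions leave finitely many closed orbits $(\varphi,x)$. Hence $\mc R\rho$ is finite-dimensional.

Decompose $\rho=\sum_i\rho_i$ into generalized eigenvectors for the subalgebra generated by the excursion operators and the $\sT_{V,w}$. This subalgebra preserves families, so the $\rho_i$ are families. The eigenvalue of $\rho_i$ is evaluation at a point $(\varphi_i,x_i)$ with closed orbit, and after conjugation $x_i=s$. In particular, the constituents of $\rho_i$ have parameter $\varphi_i$.

Let $v(w)=r>0$. By Proposition \ref{red}, a polynomial in $S^{-1/r}_{V,w}$ with distinct roots kills all $\Red_{-1/r,\beta}\Theta$. By Proposition \ref{weil}, the same polynomial in $\sT_{V,w}$ kills $\rho$. Therefore $\sT_{V,w}\rho_i=\tr(s\varphi_i(w)\mid V)\rho_i$, which proves (2).
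\end{proof}

\section{Unitary and odd orthogonal groups}

Let $G$ be as in Theorem \ref{classical}. Let $K$ be the quadratic extension in the unitary case, and let $K=F$ otherwise. Put $R_d=\Res_{K/F}GL_d$. We identify parameters with their standard representations, which determine them \cite[Theorem 8.1]{GGP}. We fix $t=-1/r$ and write $\varphi_r(w)=s^{v(w)/r}\varphi(w)$ for $w\in W_{F_r}$. We need three known results.

\begin{fact}\label{known}
\begin{enumerate}
\item For inner forms of general linear, unitary and odd special orthogonal groups over any $p$-adic field, the Fargues--Scholze parameter is the semisimplification of the classical parameter \cite{FS,HKW,DHKZ}.
\item Let $\Theta_\phi$ be the stable character of a discrete parameter $\phi$, and let $\tau$ be a unitary supercuspidal representation of $R_d(F)$. The coefficient of $\tau|\cdot|^x$ in the Jacquet module of $\Theta_\phi$ is zero unless $\tau\boxtimes S_{2x+1}\subset\phi$. In that case, for $x\geq1$, it is the stable character obtained by replacing this block with $\tau\boxtimes S_{2x-1}$ \cite{Moe,Xu}.
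\item For general linear groups, the composite of a virtual character with the norm map is a virtual twisted character of the base change, and semisimple parameters are restricted to $W_{F_r}$ \cite{AC}.
\end{enumerate}
\end{fact}

For $\beta=1$, the element $g$ is the norm of $\Phi$, and the factor $\langle\lambda,s\rangle$ with $s$ central is the unramified character with parameter $s^{v/r}$. So Fact \ref{known}(3) and parabolic induction show that, for $R_d$ and any $s$, the map $\Red_{t,1}$ takes the parameter $\varphi$ to $\varphi_r$.

\begin{lemma}\label{discrete}
Let $H$ be elliptic, and let $\phi$ be a discrete parameter of $H$. Let $\varphi$ be the semisimplification of $\Leta\circ\phi$. For basic $\beta$, every constituent $\pi$ of $\Red_{t,\beta}\Theta_\phi$ has parameter $\varphi_r$.
\end{lemma}
\begin{proof}
Following M\oe glin's method, we read off the parameter from Jacquet modules in a larger group. The group $H$ has two factors, on which $s=\pm1$. List the blocks of both components of $\phi$ as $\tau_i\boxtimes S_{k_i}$, with $k_1\le k_2\le\cdots$. Choose large integers $k_1^*<k_2^*<\cdots$ with $k_i^*\equiv k_i\pmod 2$. Replacing each $k_i$ by $k_i^*$ gives a discrete parameter $\phi^*$ of an endoscopic group of a larger classical group.

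We pass from $\phi^*$ to $\phi$ by lowering the first block in steps of two until it has size $k_1$, then lowering the second, and so on. Consider one step $\phi''\to\phi'$, from a group $G''$ to a group $G'$, which lowers a block $\tau\boxtimes S_{2x+1}$. By our choices, this is the only block of its size in $\phi''$.

Since $\nu_\beta=0$, the class $\beta$ remains basic in $G'$ and $G''$. By the twisted Casselman formula \cite{HL} and Lemma \ref{descent}, the Jacquet module of $\Red_{t,\beta}\Theta_{\phi''}$ at $R_d\times G'$ is $\sum_e\Red_{t,(1,\beta)}(r_e\Theta_{\phi''})$. Take the part in which all cuspidal exponents on $R_d$ equal $x$. By Fact \ref{known}(2) and (3), it is
\[
\Red_{t,1}(\tau|\cdot|^x)\boxtimes\Red_{t,\beta}\Theta_{\phi'},
\]
and the first factor is nonzero. Parameters are compatible with parabolic induction \cite[Corollary IX.7.3]{FS}. So each constituent $\pi'$ of $\Red_{t,\beta}\Theta_{\phi'}$ gives a constituent $\pi''$ of $\Red_{t,\beta}\Theta_{\phi''}$ with $\varphi_{\pi''}-\varphi''_r=\varphi_{\pi'}-\varphi'_r$, as virtual representations of $W_{KF_r}$.

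Iterating, we find a constituent $\pi^*$ of $\Red_{t,\beta}\Theta_{\phi^*}$ with
\[
\varphi_{\pi^*}=\varphi_r^*+\varphi_\pi-\varphi_r .
\]
It is tempered by Proposition \ref{red}. Let $\xi$ be an irreducible bounded representation of $W_{KF_r}$. By Fact \ref{known}(1), the multiplicity of $\xi|\cdot|^x$ in $\varphi_{\pi^*}$ is at least that of $\xi|\cdot|^y$ whenever $y\in x+\Z$ and $y\ge|x|$.

For each constituent $\xi|\cdot|^x$ of $\varphi_r$, choose such a $y$ larger than all exponents in $\varphi_\pi$ and $\varphi_r$. We may assume that all $k_i^*$ exceed $2y+1$. Then $\xi|\cdot|^x$ and $\xi|\cdot|^y$ have the same multiplicity in $\varphi_r^*$. It follows that $\xi|\cdot|^x$ has multiplicity at least zero in $\varphi_\pi-\varphi_r$. Thus $\varphi_\pi$ contains $\varphi_r$, and the two have the same dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
We verify (C). First consider $R_d$ with $s$ central. The Jacquet--Langlands correspondence and Jacquet modules preserve semisimple parameters. So by Fact \ref{known}(1), only the expected parameter occurs in Theorem \ref{main}(2). As $s$ is central, this gives \eqref{avg} for $R_d$, and hence (C) for $R_d$.

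Now let $\beta$ have type $P$ in $G$, with $M=\prod_i R_{d_i}\times G'$, and use \eqref{redlevi}. On the elliptic set only the data $e$ that are elliptic for $M$ contribute, and for these $s$ is central on each $R_{d_i}$. Modulo properly induced stable characters, $r_e\Theta$ is a combination of stable characters of discrete parameters of $H_e$ \cite{Art,Mok}. Their semisimplifications map to $\varphi^H$, by Fact \ref{known}(1) and compatibility with parabolic induction.

Each such character is a product over the factors of $M$, and so is its transfer. The general linear factors satisfy (C) by the previous paragraph, and the factor $G'$ does so by Lemma \ref{discrete}. This proves \eqref{avg}.

For an Arthur parameter, all constituents of $S\Theta_{\psi^H}$ have semisimplified parameter $\varphi_{\psi^H}$. The endoscopic character identity gives $\Red_1S\Theta_{\psi^H}=\sum_\pi\langle\pi,ss_\psi\rangle\pi$, and the last formula follows.
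\end{proof}

\appendix
\section{Twisted transfer factors}

We prove Proposition \ref{factor}. For $\beta=1$ and $t=-1/r$, an exact formula is due to Kottwitz \cite[Appendix]{Mor}.

Let $\mb G=\Res_{F_r/F}G$, with the automorphism $\theta$ induced by $\sigma^m$, and use the same notation for tori. The group $\mb G(\breve F)$, with its action of $\sigma^\Z\times\theta^\Z$, is induced from $G(\breve F)$ along a subgroup of index $r$. By Shapiro's lemma, $\tJ_\beta$ is the set of $F$-points of an inner twist of $\mb G\theta$, and the norm of $\delta$ is $g$.

Dually, $\widehat{\mb G}$ is induced from $\widehat G$ along a subgroup of $W_F\times\widehat\theta^{\Z}$. We identify this subgroup with $W_F\times\Z$, so that $\widehat\theta^r$ generates $\Z$. By Shapiro's lemma, the homomorphism $(h,i)\mapsto\Leta(h)s^i$ gives an embedding $\LH\to{}^L\mb G$ and an element $\tilde s\widehat\theta$ commuting with it. This is the twisted endoscopic datum.

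For a torus $T$, the same two applications of Shapiro's lemma give
\begin{align*}
B(\mb T\xrightarrow{1-\theta}\mb T)&=B(T)\times T(F),\\
H^1(W_F,\widehat{\mb T}\xrightarrow{1-\widehat\theta}\widehat{\mb T})&=\widehat T^\Gamma\times H^1(W_F,\widehat T).
\end{align*}
Kottwitz \cite[\S\S9--11]{Kot} defines a pairing between the groups on the left, which extends that of \cite[Appendix A]{KS}. It is functorial, and it is algebraic in the second variable. On the image of $\mb T(F)$ it is the Langlands pairing, and on the image of $\widehat{\mb T}^\Gamma$ it is the pairing with $B(\mb T)$. We fix signs, independently of $t$, so that for $t=0$ it equals $\langle\lambda,s\rangle\langle\gamma,a\rangle$.

\begin{lemma}\label{pairing}
There is an integer $k$, independent of $T$, such that
\[
\langle(\lambda,\gamma),(s,a)\rangle=\langle\lambda,s\rangle\,\langle\gamma,a\rangle\,\langle\kappa_T(\gamma),s\rangle^k .
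\]
\end{lemma}
\begin{proof}
The pairing is bimultiplicative, so there are four components to compute.

\emph{The component $(\lambda,a)$.} The class $\lambda$ comes from $\Res_{E/F}\Gm$ for every large $E$. If $a$ has finite order, it becomes trivial there for suitable $E$. Classes of finite order are Zariski dense, so this component is trivial.

\emph{The component $(\lambda,s)$.} We reduce to $\Res_{E/F}\Gm$, and then by the norm map to $\Gm$. There $u\in\widehat{\mb T}^\Gamma$ maps to a class with $s=u^r$, and it pairs with $\lambda$ to give $u^{r\lambda}$. So this component is $\langle\lambda,s\rangle$.

\emph{The component $(\gamma,a)$.} Embed $T$ in $\Res_{F_r/F}T$. Then $a$ extends and $\gamma$ becomes a norm $N(z)$. The image of $z\in\mb T(F)$ is $(-j\kappa(z),N(z))$. It pairs with $a$ to give $\langle z,a|_{W_{F_r}}\rangle=\langle\gamma,a\rangle$.

\emph{The component $(\gamma,s)$.} By Lang's theorem, an element of $\ker\kappa_T$ is the norm of some $z$ with trivial Kottwitz invariant. Such a $z$ pairs trivially with $s$, whose restriction to $W_F$ is unramified. So this component is given by a functorial homomorphism $(X_I)^\sigma\to X_\Gamma$, where $X=X_*(T)$ and $I$ is the inertia group. For $\Gm$ it is multiplication by some integer $k$.

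In general, replace $\Gamma$ by a finite quotient. An element of $(X_I)^\sigma$ is represented by $x\in X$ with $(\sigma-1)x=\sum_{\iota\in I}(\iota-1)y_\iota$. We may replace $X$ by the module with generators $x,y_\iota$ and this one relation. That module is torsion-free, because $\sigma$ and $I$ generate $\Gamma$, and its coinvariants are free. So elements of $X_\Gamma$ are detected by maps to $\Z$, and the homomorphism is $k$ times the canonical one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{factor}]
Take two related pairs $(\gamma_{H,i},\delta_i)$, $i=1,2$. Let $x_i=(\lambda_i,\gamma_i)$ be their classes, with tori $T_i\subset G$. Put $y_i=(s,a_i)$, where $a_i$ is the Langlands--Shelstad cocycle comparing the two embeddings of ${}^LT_i$ in $\LG$. Then $\Delta(\gamma_{H,i},\gamma_i)$ is a constant times $\Delta_I\Delta_{II}\langle\gamma_i,a_i\rangle$.

The twisted terms $\Delta_I$ and $\Delta_{II}$ of \cite[\S\S4.2--4.3]{KS} are built from $\mb G^\theta=G$, from the norm of $\delta_i$, and from the product $s$ of the components of $\tilde s$. So they equal the ordinary terms.

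Let $S=(\mb T_1\times\mb T_2)/Z(\mb G)$, and let $U$ be the analogous torus for $\mb G_{\mathrm{sc}}$. The relative term $\Delta_{III}$ of \cite[\S\S4.4, 5.4]{KS} is the pairing of a class $\mb V\in H^1(F,U\to S)$ with a class $\mb A\in H^1(W_F,\widehat S\to\widehat U)$.

The class $\mb V$ is formed by conjugating the inner twisting cocycle and $\delta_i$ into $\mb T_i$. This procedure yields $x_i$, up to central elements that do not depend on $i$ and therefore cancel in $S$. Hence $\mb V$ and $(x_1,x_2^{-1})$ have the same image in $B(S\to S)$.

The $\widehat U$-component of $\mb A$ is the image of $(\tilde s,\tilde s,1)\in\widehat S$. Together with the $\widehat S$-component of $\mb A$, this element forms a hypercocycle for $\widehat S\to\widehat S$. Indeed, the hypercocycle identity can be checked in $\widehat U\times\widehat{\mb T}_1\times\widehat{\mb T}_2$, into which $\widehat S$ embeds. In $\widehat U$ it is the identity for $\mb A$. In $\widehat{\mb T}_i$ it holds because $\tilde s\widehat\theta$ commutes with $\LH$, and the resulting class is $y_i$.

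By functoriality, $\Delta_{III}=\langle x_1,y_1\rangle/\langle x_2,y_2\rangle$. Lemma \ref{pairing} now shows that the relative twisted transfer factor is the ratio of the two values of the function in the proposition.
\end{proof}

\end{document}
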